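\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On rounding fractional colorings of bounded degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how many colors are lost when a fractional coloring of a graph is rounded to a proper coloring. The classical answer is a factor of $O(\log n)$, where $n$ is the number of vertices.

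We show that the loss can be bounded polylogarithmically in the maximum degree $\Delta$ alone: every graph satisfies $\chi=O(\chi_f\log^8\Delta)$, and the rounding takes polynomial time. In particular, $3$-colorable graphs can be efficiently colored with $O(\Delta^{1/3}\log^9\Delta)$ colors. This removes the dependence on $n$ from the theorem of Karger, Motwani, and Sudan; the best previous bound independent of $n$ that we know of was $\Delta^{1-o(1)}$.

The same rounding theorem shows that every finitely generated group with property A has polynomial dimension growth, and answers a question of Dranishnikov and Sapir about colorings of $\Z^d$. The proof uses the binary tree reduction of Jain and Tu to pass to graphs of maximum degree three.
\end{abstract}

\maketitle

\section{Introduction}

Many coloring arguments begin by producing a random independent set. The \emph{fractional chromatic number} $\chi_f(G)$ is the least $\kappa$ for which some random independent set of $G$ contains each vertex with probability at least $1/\kappa$. Independent samples from this distribution soon cover all $n$ vertices, and so
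\begin{equation}\label{eq:lovasz}
\chi_f(G)\le\chi(G)=O(\chi_f(G)\log n);
\end{equation}
see Lov\'asz \cite{Lov75}. The logarithm comes from a union bound over the vertices. When $G$ has maximum degree $\Delta$, it is natural to ask whether $n$ can be replaced by $\Delta$. The Lov\'asz local lemma does not apply, since a single sample decides the fate of every vertex and the bad events need have no independence at all.

\medskip
\paragraph{\bf Approximate coloring} The question is prominent in semidefinite rounding. Karger, Motwani, and Sudan \cite{KMS} showed how to color a $k$-colorable graph in polynomial time with
\[
O\bigl(\Delta^{1-2/k}\log^{1/2}\Delta\cdot\log n\bigr)
\]
colors, and Halperin, Nathaniel, and Zwick \cite{HNZ} reduced $\log^{1/2}\Delta$ to $\log^{1/k}\Delta$. Only a vector $k$-coloring of the graph is used, and under that hypothesis the exponent $1-2/k$ is optimal by work of Feige, Langberg, and Schechtman \cite{FLS}. Recent progress on $3$-colorable graphs \cite{BHL,DKYY} concerns degrees polynomial in $n$, where the factor $\log n$ is harmless.

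For graphs of constant degree, however, this factor makes the guarantee worse than the greedy bound $\Delta+1$. The bounds that are independent of $n$ come from the theory of $K_r$-free and locally colorable graphs, due to Johansson (see Molloy \cite{Mol}, and Bansal, Gupta, and Guruganesh \cite{BGG} for algorithms). These save roughly a factor of $\log\Delta$ over the greedy bound. We are not aware of an earlier polynomial time algorithm that colors $3$-colorable graphs with $O(\Delta^{1-c})$ colors for some $c>0$. Nor are we aware of an earlier proof that $\chi_f\le3$ implies $\chi=O(\Delta^{1-c})$.

\medskip
\paragraph{\bf Local covering problems} Our argument uses only two properties of independent sets, which we isolate in the following definition.

\begin{definition}\label{def:local}
Let $G=(X,E)$ be a finite graph. A family $\F$ of subsets of $X$ is \emph{$G$-local} if it is closed under taking subsets, and if $S\cup T\in\F$ whenever $S,T\in\F$ are disjoint and no edge of $G$ joins $S$ to $T$.
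\end{definition}

\begin{remark}
Independent sets form a $G$-local family. So do the sets that induce forests, and the sets all of whose components have diameter at most a given number.
\end{remark}

The last family is the one relevant to coarse geometry. For a metric space $X$, let $\operatorname{col}_r(X)$ be the least number of colors with which $X$ can be colored so that the monochromatic $r$-connected components have uniformly bounded diameter. (Points are $r$-connected if they are joined by a chain with steps of length at most $r$.) The growth of this function in $r$ is the \emph{dimension growth} of $X$, studied by Dranishnikov and Sapir \cite{DS}. They asked whether, for some fixed $r$, the number $\operatorname{col}_r(\Z^d,\ell_1)$ grows at least like a positive power of $d$. A positive answer would imply that Thompson's group $F$ has exponential dimension growth. In the other direction, Ozawa \cite{Oza} proved that subexponential dimension growth implies property A. As we will see, property A is the fractional version of this coloring problem.

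Some loss in the rounding is unavoidable, even for independent sets.

\begin{example}\label{ex:kneser}
The Kneser graph on the $k$-element subsets of $[3k]$ has $\chi_f=3$ and degree $\Delta=\binom{2k}{k}\le4^k$. By Lov\'asz's theorem \cite{Lov78}, its chromatic number is $k+2=\Omega(\log\Delta)$.
\end{example}

\paragraph{\bf Our contribution} We show that for every $G$-local family, fractional covers can be rounded with a loss polylogarithmic in $\Delta$ and independent of $n$ (Theorem~\ref{thm:main}). Thus $\chi=O(\chi_f\log^8\Delta)$, which is optimal up to the exponent $8$ by Example~\ref{ex:kneser}. We give two applications. Corollary~\ref{cor:kms} colors vector $k$-colorable graphs with $O(\Delta^{1-2/k}\log^9\Delta)$ colors in polynomial time. Corollary~\ref{cor:dim} answers the question of Dranishnikov and Sapir in the negative and gives a converse to Ozawa's theorem for groups.

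The proof repeatedly halves the number of sets in a multiple cover, as in the construction of $\varepsilon$-approximations in discrepancy theory \cite{Mat}. The sets are paired, and one member of each pair is kept. The choice is allowed to differ between different parts of the graph, provided that it is governed by a slowly varying phase.

To construct the phases we use the main idea of Jain and Tu \cite{JT}. They replace each point by a binary tree whose edges are very short, and attach each pairwise constraint to its own pair of leaves. The resulting graph has maximum degree three but still enforces all the original constraints. In \cite{JT} this yields lower bounds for graphically local metric embeddings. Here it yields an upper bound: in Section~\ref{sec:three} we construct the phases on graphs of maximum degree three, and in Section~\ref{sec:general} the trees transfer the result to degree $\Delta$ at a cost polynomial in their height. Without the trees, our argument would lose a power of $\Delta$.

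The construction in Section~\ref{sec:three} minimizes a top eigenvalue, which serves as a regularized maximum; compare Pesenti and Vladu \cite{PV}. It borrows two further classical ideas. One is to move within a subspace on which the dangerous linear forms vanish, as in Beck and Fiala \cite{BF} and Lovett and Meka \cite{LM}. The other is to take the trace of a second variation over a family of test fields, as in Simons \cite{Sim}.

Throughout, logarithms are natural, and implicit constants are absolute unless stated otherwise.

\section{Slowly varying phases for graphs of maximum degree three}\label{sec:three}

Let $q$ phases be chosen independently and uniformly from $[0,\pi]$. Any fixed large set of them is very likely to be nearly equidistributed. If each vertex of a huge graph inspects its own set, then some vertices will be disappointed. The next result says that all vertices can be satisfied if the phases may change slowly along the edges.

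\begin{theorem}\label{thm:phases}
There is an absolute constant $C$ such that the following holds. Let $H=(V,E)$ be a finite graph of maximum degree at most $3$. Let $q,\alpha\ge1$, $K\ge2$ and $b\ge CK^{30}\alpha^4$ be integers. For each $x\in V$ and $k\in[K]$, let $a_{x,k}\in\R^q$ satisfy
\[
\|a_{x,k}\|_1\le1,\qquad \|a_{x,k}\|_\infty\le 2/b.
\]
Then there is $w=(w_x^j)\in[0,\pi]^{V\times[q]}$ such that
\begin{align}
\sum_{k=1}^K\Bigl(\sum_{j=1}^q a_{x,k}^j\cos(kw_x^j)\Bigr)^2&\le\frac5{K^2}&&\forall x\in V,\label{eq:equi}\\
|w_x^j-w_y^j|&\le\frac{\log(12q)}{\alpha}&&\forall\{x,y\}\in E,\ j\in[q].\label{eq:slow}
\end{align}
For rational input, such a $w$ can be found in time polynomial in $q$, $b$ and the input size.
\end{theorem}

\begin{remark}
The hypothesis on $b$ does not involve $|V|$. It is also important that \eqref{eq:slow} holds for every coordinate $j$ separately.
\end{remark}

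We first define the function to be minimized. Put $n=|V|$ and orient the edges arbitrarily. For $h\in\R^V$ and $e=(x,y)$, write $\nabla_eh=h_x-h_y$. For $w\in\R^{V\times[q]}$, set
\begin{gather*}
c_{x,k}=\sum_ja_{x,k}^j\cos(kw_x^j),\qquad U_x=K^2\sum_{k=1}^Kc_{x,k}^2,\\
\varphi(t)=\frac{\cosh(\alpha t)-1}{q},\qquad \varphi_e^j=\varphi(\nabla_ew^j),\qquad F_e=\sum_j\varphi_e^j .
\end{gather*}
The \emph{load} of a vertex $x$ is
\[
\Phi_x=U_x+\sum_{e\ni x}F_e .
\]
It suffices to find $w\in[0,\pi]^{V\times[q]}$ for which all loads are at most $5$. Indeed, $U_x\le5$ is \eqref{eq:equi}, and $F_e\le5$ gives $\cosh(\alpha\nabla_ew^j)\le6q$, which implies \eqref{eq:slow}.

Give each pair of distinct vertices the weight $\omega_{xy}=\mathbf 1_{\{x,y\}\in E}+1/n$, and let $L$ be the Laplacian matrix of these weights. It is positive semidefinite, and its diagonal entries are at most $4$. This is where the degree bound enters. Let $\lambda(w)$ be the largest eigenvalue of
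\[
M(w)=\operatorname{diag}(\Phi)-L .
\]
Testing on the constant vector and on the coordinate vectors gives
\begin{equation}\label{eq:sandwich}
\lambda\ge0,\qquad \max_x\Phi_x-4\le\lambda\le\max_x\Phi_x .
\end{equation}
Our goal is therefore to make $\lambda\le1$.

By the Perron--Frobenius theorem, $\lambda$ is simple and has a positive unit eigenvector $v$. For $f,h\in\R^V$, define
\[
\ip fh=\sum_xv_x^2f_xh_x,\qquad \|h\|^2=\ip hh,\qquad \En(h)=\sum_{\{x,y\}\subseteq V}\omega_{xy}v_xv_y(h_x-h_y)^2 .
\]
Products of functions are taken pointwise, and $|\cdot|$ denotes the unweighted Euclidean norm. The equation $Mv=\lambda v$ gives the usual ground state identity
\[
(vh)^{\mathsf T}(\lambda I-M)(vh)=\En(h).
\]
Dividing an orthonormal eigenbasis of $M$ by $v$, we obtain a basis $\psi_1=1,\psi_2,\dots,\psi_n$ that is orthonormal for $\ip\cdot\cdot$ and diagonalizes $\En$. Write $\theta_i=\En(\psi_i)$, ordered so that $0=\theta_1<\theta_2\le\dots\le\theta_n$. The eigenvalues of $M$ are the numbers $\lambda-\theta_i$. Since $v_xv_y\ge v_x^2v_y^2$, we have $\En(h)\ge\|h\|^2/n$ whenever $\ip h1=0$. Hence $\theta_2\ge1/n$ for every $w$.

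Let primes denote derivatives in a direction $\xi\in\R^{V\times[q]}$. The standard perturbation formulas for a simple eigenvalue \cite[Chapter~II]{Kat} read
\begin{equation}\label{eq:pert}
\lambda'=\ip{\Phi'}{1},\qquad \lambda''=\ip{\Phi''}{1}+2\sum_{i\ge2}\frac{\ip{\Phi'}{\psi_i}^2}{\theta_i}.
\end{equation}

\begin{definition}
Let $\Lambda=K^3+5$ and $\delta=(\pi qbn^2\Lambda^2)^{-1}$. A point $w\in[0,\pi]^{V\times[q]}$ is \emph{nearly optimal} if $\lambda(w)\le K^3$ and, in every direction $\xi$,
\[
|\lambda'|\le\delta|\xi|,\qquad \lambda''\ge-\delta|\xi|^2 .
\]
\end{definition}

\begin{lemma}\label{lem:find}
A nearly optimal point exists and can be found in polynomial time.
\end{lemma}

\begin{proof}
The folding map $t\mapsto\arccos(\cos t)$ from $\R$ to $[0,\pi]$ is $1$-Lipschitz and preserves each $\cos(kt)$. Applying it to all coordinates increases no load, and hence does not increase $\lambda$. A minimizer of $\lambda$ on the compact set $[0,\pi]^{V\times[q]}$ is therefore a minimizer on all of $\R^{V\times[q]}$. Since $|c_{x,k}|\le1$, we have $\lambda(0)\le K^3$, so this minimizer is nearly optimal.

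For the algorithm, start at $w=0$ and decrease $\lambda$ as follows. At the current point all loads are at most $\Lambda$, by \eqref{eq:sandwich}. Within distance $1/\alpha$ of this point, each hyperbolic cosine changes by a factor of at most $e^2$, so the first three derivatives of $\Phi$ are polynomially bounded there. As the spectral gap is at least $1/n$, the first three derivatives of $\lambda$ are bounded there by some polynomial quantity $P\ge\alpha$.

If the gradient of $\lambda$ has norm at least $\delta/2$, a step of length $\delta/(2P)$ against it decreases $\lambda$ by at least $\delta^2/(8P)$. If the Hessian has an eigenvalue at most $-\delta/2$, take a step of the same length along the eigenvector, with the sign that makes the linear term nonpositive. This decreases $\lambda$ by at least $\delta^3/(24P^2)$. After each step, fold. Since $0\le\lambda\le K^3$, after polynomially many steps neither case applies, and the point is nearly optimal. Both the tests and the gains have inverse polynomial slack, so it is enough to compute to inverse polynomial precision.
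\end{proof}

For the rest of this section, fix a nearly optimal point $w$. We record some elementary estimates. The eigenvalue equation at $x$ is
\[
(\lambda-\Phi_x+L_{xx})v_x=\sum_{y\ne x}\omega_{xy}v_y,
\]
and its left side is at most $(\Lambda-1)v_x$. It follows that $v_y\le\Lambda v_x$ whenever $\{x,y\}\in E$. Since $\sum_yv_y\ge1$, it also follows that $v_x\ge1/(n\Lambda)$, and so
\begin{equation}\label{eq:norms}
|h|^2\le n^2\Lambda^2\|h\|^2\qquad\forall h\in\R^V.
\end{equation}
For an edge $e=(x,y)$, let
\[
m_e=v_x^2+v_y^2,\qquad \bar h_e=\sqrt{(h_x^2+h_y^2)/2},\qquad \tilde\varphi_e^j=\varphi_e^j+2/q,
\]
and define
\[
B_j(h)=\sum_em_e\varphi_e^j\,\bar h_e^2,\qquad \En_j(h)=\sum_em_e\tilde\varphi_e^j\,(\nabla_eh)^2 .
\]
We have $m_e\le2\Lambda v_xv_y$ and $\sum_j\tilde\varphi_e^j=F_e+2\le2\Lambda$. As $\Lambda\le2K^3$, this gives
\begin{equation}\label{eq:energy}
\sum_j\En_j(h)\le16K^6\,\En(h).
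\end{equation}
Write $\dot\varphi$ and $\ddot\varphi$ for the derivatives of the one-variable function $\varphi$. At $t=\nabla_ew^j$, they satisfy
\begin{equation}\label{eq:phi}
t\dot\varphi(t)\ge2\varphi_e^j,\qquad |\dot\varphi(t)|=\alpha\sqrt{\varphi_e^j\tilde\varphi_e^j},\qquad 0\le\ddot\varphi(t)\le\alpha^2\tilde\varphi_e^j .
\end{equation}
Finally, let
\[
\partial_jU_x=\frac{\partial U_x}{\partial w_x^j}=-2K^2\sum_kkc_{x,k}a_{x,k}^j\sin(kw_x^j).
\]
The hypotheses on $a_{x,k}$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:force}
|\partial_jU_x|\le\frac{4K^4}b,\qquad \sum_j|\partial_jU_x|\le2K^{5/2}\sqrt{U_x}\le2K^4,\qquad \sum_j(\partial_jU_x)^2\le\frac{8K^8}b .
\end{equation}

The first order condition yields a Caccioppoli-type inequality. It says that a single coordinate $j$ accounts for very little of the edge cost, as seen by any slowly varying test function.

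\begin{lemma}\label{lem:first}
For every $j\in[q]$ and $h\in\R^V$,
\[
B_j(h)\le\pi\ip{|\partial_jU|}{h^2}+\pi^2\alpha^2\En_j(h)+\frac{\|h\|^2}{qb}.
\]
\end{lemma}

\begin{proof}
Let $f=h^2w^j$, and take the direction $\xi$ with $\xi^j=f$ and all other coordinates zero. By \eqref{eq:norms}, we have $\delta|\xi|\le\delta\pi|h|^2\le\|h\|^2/(qb)$. By \eqref{eq:pert},
\[
\lambda'=\ip{\partial_jU}{f}+\sum_em_e\,\dot\varphi(\nabla_ew^j)\,\nabla_ef .
\]
Since $0\le f\le\pi h^2$, near optimality gives
\[
\sum_em_e\,\dot\varphi(\nabla_ew^j)\,\nabla_ef\le\pi\ip{|\partial_jU|}{h^2}+\frac{\|h\|^2}{qb}.
\]
For $e=(x,y)$, we have
\[
\nabla_ef=\bar h_e^2\,\nabla_ew^j+\frac{w_x^j+w_y^j}2\,(h_x^2-h_y^2),
\]
and the last term is at most $2\pi\bar h_e|\nabla_eh|$ in absolute value. Hence, by \eqref{eq:phi},
\begin{align*}
\dot\varphi(\nabla_ew^j)\,\nabla_ef&\ge2\varphi_e^j\bar h_e^2-2\pi\alpha\sqrt{\varphi_e^j\tilde\varphi_e^j}\;\bar h_e|\nabla_eh|\\
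&\ge\varphi_e^j\bar h_e^2-\pi^2\alpha^2\tilde\varphi_e^j(\nabla_eh)^2 .
\end{align*}
Multiply by $m_e$ and sum over $e$.
\end{proof}

We turn to the second order condition. The difficulty in \eqref{eq:pert} comes from the terms in which $\theta_i$ is small. We will make these terms vanish. There are $N$ of them, for some $N$ over which we have no control, but the same eigenfunctions supply $qN$ directions in which to move. Set
\[
\tau=\frac1{K^2\alpha^2\sqrt b}.
\]

\begin{lemma}\label{lem:second}
There is an index $i$ with $\theta_i\le\tau$ and $\ip U{\psi_i^2}=O(K^{10}\alpha^2/\sqrt b)$.
\end{lemma}

\begin{proof}
Let $N\ge1$ be the number of indices with $\theta_i\le\tau$. To $g\in\R^{q\times N}$ associate the direction $\xi$ given by $\xi^j=\sum_{i\le N}g_{ji}\psi_i$, so that $\sum_j\|\xi^j\|^2=|g|^2$. Consider the following quadratic forms in $g$:
\begin{align*}
Q_0&=-2K^2\sum_xv_x^2\sum_kk^2c_{x,k}\sum_ja_{x,k}^j\cos(kw_x^j)\,(\xi_x^j)^2,\\
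Q_1&=2K^2\sum_xv_x^2\sum_kk^2\Bigl(\sum_ja_{x,k}^j\sin(kw_x^j)\,\xi_x^j\Bigr)^2,\\
Q_2&=\sum_em_e\sum_j\ddot\varphi(\nabla_ew^j)\,(\nabla_e\xi^j)^2,\\
Q_3&=2\sum_{l>N}\ip{\Phi'}{\psi_l}^2/\theta_l .
\end{align*}
Then $\ip{\Phi''}1=Q_0+Q_1+Q_2$, and the forms $Q_1,Q_2,Q_3$ are positive semidefinite. Let
\[
Z=\{g:\ip{\Phi'}{\psi_l}=0\text{ for all }l\le N\},
\]
a subspace of codimension at most $N$. For $g\in Z$, formula \eqref{eq:pert}, near optimality and \eqref{eq:norms} give
\[
Q_0+Q_1+Q_2+Q_3=\lambda''\ge-\frac{|g|^2}{qb}.
\]
We take the trace of this inequality over $Z$. Since $|Q_0|\le(4K^5/b)|g|^2$, the trace of $Q_0$ over $Z$ exceeds its full trace by at most $4K^5N/b$. The traces of the other forms can only increase when we pass to the full space. Therefore
\begin{equation}\label{eq:trace}
-\Tr Q_0\le\frac{(4K^5+1)N}b+\Tr Q_1+\Tr Q_2+\Tr Q_3 .
\end{equation}

We compute these traces in the standard basis. The basis vector $(j,i)$ corresponds to $\xi^j=\psi_i$, with all other coordinates zero. Summing over $j$ first, we find
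\[
-\Tr Q_0=2K^2\sum_{i\le N}\sum_xv_x^2\psi_i(x)^2\sum_kk^2c_{x,k}^2\ge2\sum_{i\le N}\ip U{\psi_i^2}.
\]
Since $\sum_j(a_{x,k}^j)^2\le2/b$, we have $\Tr Q_1\le4K^5N/b$. By \eqref{eq:phi} and \eqref{eq:energy},
\[
\Tr Q_2\le\alpha^2\sum_{i\le N}\sum_j\En_j(\psi_i)\le16K^6\alpha^2\tau N .
\]

It remains to bound $\Tr Q_3$. We have $Q_3=2\max_h\ip{\Phi'}h^2$, where $h$ ranges over the span of the $\psi_l$ with $l>N$, subject to $\En(h)\le1$. Every such $h$ satisfies $\|h\|^2\le1/\tau$. So Lemma~\ref{lem:first}, \eqref{eq:force} and \eqref{eq:energy} give
\begin{equation}\label{eq:Bj}
B_j(h)=O\Bigl(\frac{K^4}{b\tau}+\alpha^2K^6\Bigr)\qquad\forall j\in[q].
\end{equation}
For the basis vector $(j,i)$,
\[
\ip{\Phi'}h=\ip{\psi_i\,\partial_jU}h+\sum_{e=(x,y)}(v_x^2h_x+v_y^2h_y)\,\dot\varphi(\nabla_ew^j)\,\nabla_e\psi_i .
\]
Here $|v_x^2h_x+v_y^2h_y|\le\sqrt2\,m_e\bar h_e$. By \eqref{eq:phi} and the Cauchy--Schwarz inequality,
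\[
\ip{\Phi'}h^2\le\frac2\tau\,\|\psi_i\,\partial_jU\|^2+4\alpha^2B_j(h)\,\En_j(\psi_i).
\]
Insert \eqref{eq:Bj}, which is uniform in $h$ and $j$. Then sum over $j$, using \eqref{eq:force} and \eqref{eq:energy}, and finally over $i\le N$. This gives
\[
\Tr Q_3=N\cdot O\Bigl(\frac{K^8}{b\tau}+\frac{K^{10}\alpha^2}b+K^{12}\alpha^4\tau\Bigr).
\]
With our choice of $\tau$, every term on the right side of \eqref{eq:trace} is $O(NK^{10}\alpha^2/\sqrt b)$. The lemma follows by averaging over $i\le N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phases}]
Let $w$ be the point given by Lemma~\ref{lem:find}, and let $\psi=\psi_i$ be given by Lemma~\ref{lem:second}. Put $u=\ip U{\psi^2}$. The hypothesis on $b$ gives $u=O(C^{-1/2}K^{-5})$.

Sum Lemma~\ref{lem:first} over $j$ with $h=\psi$. By \eqref{eq:force}, \eqref{eq:energy} and the inequality $\ip{\sqrt U}{\psi^2}\le\sqrt u$,
\[
\sum_em_eF_e\,\bar\psi_e^2\le2\pi K^{5/2}\sqrt u+16\pi^2K^6\alpha^2\tau+\frac1b=O(C^{-1/4}).
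\]
Since $v\psi$ is a unit eigenvector of $M$ and $L$ is positive semidefinite,
\[
\lambda-\theta_i=(v\psi)^{\mathsf T}M(v\psi)\le\ip\Phi{\psi^2}\le u+2\sum_em_eF_e\,\bar\psi_e^2 .
\]
As $\theta_i\le\tau$, we conclude that $\lambda=O(C^{-1/4})$. If $C$ is large enough, then $\lambda\le1$, and \eqref{eq:sandwich} shows that all loads are at most $5$.
\end{proof}

\section{Rounding for graphs of bounded maximum degree}\label{sec:general}

We will pass from a fractional cover to an ordinary one through a sequence of multiple covers.

\begin{definition}
Let $\F$ be a family of subsets of $X$. An \emph{$(m:b)$-cover} is a sequence of $m$ members of $\F$, with repetitions allowed, such that each point of $X$ lies in at least $b$ of them.
\end{definition}

We can now state the rounding theorem.

\begin{theorem}\label{thm:main}
Let $G=(X,E)$ be a finite graph of maximum degree at most $\Delta$, where $\Delta\ge3$, and let $\F$ be a $G$-local family. Suppose that some random member of $\F$ contains each vertex with probability at least $1/\kappa$. Then $X$ can be covered by
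\[
O\bigl(\kappa\log^4\Delta\cdot\log^4(3\kappa\log\Delta)\bigr)
\]
members of $\F$, and also by $O(\kappa\log^8\Delta)$ members of $\F$. In particular,
\[
\chi(G)=O\bigl(\chi_f(G)\log^8\Delta\bigr).
\]

Moreover, given the ability to sample the random member, such a cover can be found in randomized time polynomial in $|X|$ and $\kappa$.
\end{theorem}

\paragraph{\bf Remark} We comment on the form of the bound.
\begin{enumerate}
\item The second bound follows from the first. If $\kappa\le\Delta+1$, this is immediate. Otherwise, note that $\F$ contains all singletons and hence all independent sets, so greedy coloring gives a cover of size $\Delta+1$.
\item When $\kappa$ is bounded, the theorem gives $(\log\Delta)^{4+o(1)}$ members. Example~\ref{ex:kneser} gives a lower bound of $\Omega(\log\Delta)$. We do not determine the optimal exponent; see Question~\ref{q:log}.
\item The members of the final cover are not among the samples. Each of them is assembled from pieces of many different samples, and this is where locality is used.
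\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the reduction of Jain and Tu \cite{JT}. Let $s=\lceil\log_2\Delta\rceil$. Replace each $x\in X$ by a complete binary tree of height $s$ with root $x$, and assign distinct leaves of this tree to the edges of $G$ at $x$. For each edge of $G$, join the two leaves assigned to it. The resulting graph $H$ has maximum degree at most $3$ and $O(\Delta|X|)$ vertices. Vertices that are adjacent in $G$ are at distance at most $2s+1$ in $H$.

Applying Theorem~\ref{thm:phases} to $H$ allows us to halve a cover.

\begin{claim}\label{claim:halve}
There are absolute constants $C_1,C_2\ge1$ with the following property. Let $K\ge2$ and $b$ be integers, and suppose that there is a $(2q:b)$-cover with
\begin{equation}\label{eq:need}
b\ge C_1K^{34}\bigl(\log\Delta\cdot\log(12q)\bigr)^4 .
\end{equation}
Then there is a $(q:b')$-cover with $b'\ge(1-C_2/K)\,b/2$, and it can be found in polynomial time.
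\end{claim}

\begin{proof}
Index the given sets as $S_{j,\sigma}$, with $j\in[q]$ and $\sigma\in\{+1,-1\}$. For each $x\in X$, choose a set $A(x)$ of exactly $b$ pairs $(j,\sigma)$ with $x\in S_{j,\sigma}$, and let
\[
a_{x,k}^j=\frac1b\sum_{\sigma:\,(j,\sigma)\in A(x)}\sigma^k .
\]
At the other vertices of $H$, let $a_{x,k}=0$. These vectors satisfy the hypotheses of Theorem~\ref{thm:phases}. Take $\alpha=\lceil K(2s+1)\log(12q)\rceil$. If $C_1$ is large enough, then \eqref{eq:need} implies $b\ge CK^{30}\alpha^4$. Let $w$ be the resulting family of phases. Summing \eqref{eq:slow} along a path in $H$ gives
\begin{equation}\label{eq:roots}
|w_x^j-w_y^j|\le1/K\qquad\forall\{x,y\}\in E(G),\ j\in[q].
\end{equation}
Define
\[
T_j=\Bigl\{x\in S_{j,+1}:w_x^j<\frac\pi2-\frac1K\Bigr\}\cup\Bigl\{x\in S_{j,-1}:w_x^j>\frac\pi2+\frac1K\Bigr\}.
\]
The two parts are disjoint members of $\F$, and by \eqref{eq:roots} no edge of $G$ joins them. Hence $T_j\in\F$.

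Fix $x\in X$. For $(j,\sigma)\in A(x)$, put $t_{j,\sigma}=w_x^j$ if $\sigma=+1$, and $t_{j,\sigma}=\pi-w_x^j$ if $\sigma=-1$. Let $\nu$ be the empirical measure of the $2b$ points $\pm t_{j,\sigma}$ on $\R/2\pi\Z$. Its Fourier coefficients are
\[
\hat\nu(k)=\frac1b\sum_{(j,\sigma)\in A(x)}\cos(kt_{j,\sigma})=\sum_ja_{x,k}^j\cos(kw_x^j).
\]
The Erd\H os--Tur\'an inequality \cite[Chapter~2, Theorem~2.5]{KN} states that for every arc $I$,
\[
\Bigl|\nu(I)-\frac{|I|}{2\pi}\Bigr|=O\Bigl(\frac1K+\sum_{k=1}^K\frac{|\hat\nu(k)|}k\Bigr).
\]
By \eqref{eq:equi} and the Cauchy--Schwarz inequality, the right side is $O(1/K)$. Apply this to the arc $|t|<\pi/2-1/K$. We find that at least $(1/2-O(1/K))b$ pairs in $A(x)$ satisfy $t_{j,\sigma}<\pi/2-1/K$. Each such pair gives $x\in T_j$, and no two of them have the same $j$. This proves the claim.
\end{proof}

Let $2^p$ be the least power of two that is at least $8\kappa\log(2|X|)$, and draw $2^p$ independent samples. By the Chernoff bound, a given vertex lies in fewer than $2^p/(2\kappa)$ of them with probability at most $\exp(-2^p/(8\kappa))\le1/(2|X|)$. So, with probability at least $1/2$, we obtain a $(2^p:b_p)$-cover with $b_p\ge2^p/(2\kappa)$.

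Put $\ell=\log\Delta\cdot\log(3\kappa\log\Delta)$. Let $i_0$ be the least integer with $2^{i_0}\ge C_0\kappa\ell^4$, where $C_0$ is a large absolute constant. If $p\le i_0$, we are done. Otherwise, for $i=p,p-1,\dots,i_0+1$, we apply Claim~\ref{claim:halve} to the current $(2^i:b_i)$-cover, with
\[
K_i=\bigl\lceil300\,C_2\,2^{(i-i_0)/100}\bigr\rceil .
\]
Since $\sum_{i>i_0}C_2/K_i\le1/2$, we have $b_i\ge2^i/(4\kappa)$ for as long as the claim applies.

It remains to check \eqref{eq:need} at each step. Write $t=i-i_0\ge1$. On the one hand, $b_i\ge C_02^t\ell^4/4$. On the other hand, $q=2^{i-1}\le2^tC_0\kappa\ell^4$, so
\[
\log(12q)=O\bigl(t\cdot\log C_0\cdot\log(3\kappa\log\Delta)\bigr).
\]
The right side of \eqref{eq:need} is therefore $O(2^{0.34t}\,t^4(\log C_0)^4\ell^4)$. If $C_0$ is large enough, this is at most $b_i$ for every $t\ge1$.

We end with a cover by $2^{i_0}\le2C_0\kappa\ell^4$ members of $\F$. There are at most $p$ halving steps, and each takes polynomial time.
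\end{proof}

\subsection{Applications}
Our first application is to approximate coloring. For real $k>2$, a \emph{vector $k$-coloring} assigns a unit vector $u_x$ to each vertex so that $u_x\cdot u_y\le-1/(k-1)$ for every edge $\{x,y\}$. Every $k$-colorable graph has one.

\begin{corollary}\label{cor:kms}
Fix $k>2$. Every vector $k$-colorable graph of maximum degree $\Delta\ge3$ can be properly colored, in randomized polynomial time, with $O_k(\Delta^{1-2/k}\log^9\Delta)$ colors.
\end{corollary}

By \cite{FLS}, no smaller exponent than $1-2/k$ is valid for all vector $k$-colorable graphs.

\begin{proof}
Semidefinite programming finds a vector $(k+1/n)$-coloring of an $n$-vertex graph in polynomial time \cite{KMS}. Replacing $k$ by $k+1/n$ changes the bound by a constant factor, so assume that a vector $k$-coloring is given.

We use the random independent set of \cite{KMS}. Let $g$ be a standard Gaussian vector, let $\Psi$ be the upper tail function of a standard normal variable, and let $t=\sqrt{2(1-2/k)\log(2\Delta)}$. Let $I$ consist of the vertices $x$ such that $g\cdot u_x\ge t$, while $g\cdot u_y<t$ for every neighbor $y$ of $x$.

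For an edge $\{x,y\}$, we have $|u_x+u_y|^2\le2(k-2)/(k-1)$. Both inner products are therefore at least $t$ with probability at most $\Psi(\beta t)$, where $\beta^2=2(k-1)/(k-2)$. Since $e^{z^2/2}\Psi(z)$ is decreasing in $z$,
\[
\Psi(\beta t)\le e^{-(\beta^2-1)t^2/2}\,\Psi(t)=\frac{\Psi(t)}{2\Delta}.
\]
Hence every vertex lies in $I$ with probability at least
\[
\Psi(t)/2=\Omega\bigl(\Delta^{-(1-2/k)}\log^{-1/2}\Delta\bigr).
\]
Now apply Theorem~\ref{thm:main} to the family of independent sets.
\end{proof}

Our second application is to dimension growth. Let $X$ be a countable metric space of bounded geometry, meaning that for each $r$ the balls of radius $r$ have uniformly bounded cardinality. We use the following standard form of \emph{property A} \cite{HR}. For all $r,\varepsilon>0$, there are a number $R$ and probability measures $(\mu_x)_{x\in X}$ on $X$ such that
\begin{itemize}
\item $\mu_x$ is supported in the ball of radius $R$ about $x$, and
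\item $\|\mu_x-\mu_y\|_1\le\varepsilon$ whenever $x$ and $y$ are within distance $r$.
\end{itemize}
Every finitely generated amenable group has property A.

\begin{corollary}\label{cor:dim}
Suppose that $X$ has property A, and that every ball of radius $r$ in $X$ has at most $\Delta$ points, where $\Delta\ge3$. Then $\operatorname{col}_r(X)=O(\log^8\Delta)$. In particular, for $r\ge1$:
\begin{itemize}
\item $\operatorname{col}_r(\Z^d,\ell_1)=O\bigl((r\log(2d+1))^8\bigr)$;
\item every finitely generated group $\Gamma$ with property A satisfies $\operatorname{col}_r(\Gamma)=O_\Gamma(r^8)$.
\end{itemize}
\end{corollary}

The first item answers the question of Dranishnikov and Sapir. Together with Ozawa's theorem \cite{Oza}, the second shows that for finitely generated groups, property A, subexponential dimension growth and polynomial dimension growth are equivalent.

We have not settled the following two questions.

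\begin{question}\label{q:log}
Does every graph of maximum degree $\Delta\ge3$ satisfy $\chi=O(\chi_f\log\Delta)$? This would match Example~\ref{ex:kneser} and contain \eqref{eq:lovasz}.
\end{question}

\begin{question}
Does every finitely generated group with property A satisfy $\operatorname{col}_r(\Gamma)=O_\Gamma(r)$? This would follow from a positive answer to Question~\ref{q:log} for general $G$-local families.
\end{question}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Take $R$ and $(\mu_x)$ as in the definition of property A, with $\varepsilon=1/(2\Delta)$. Let $Y\subseteq X$ be finite, and let $G$ be the graph on $Y$ that joins distinct points within distance $r$. Let $\F$ consist of the subsets of $Y$ whose $r$-connected components have diameter at most $2R$. This family is $G$-local.

We use correlated sampling, as in Kleinberg and Tardos \cite{KT}. Let $Y'$ be the finite union of the supports of the measures $\mu_x$ with $x\in Y$. Draw independent uniform pairs $(z_i,t_i)\in Y'\times[0,1]$ for $i=1,2,\dots$. Label $x$ by $z_i$, where $i$ is the first index with $t_i<\mu_x(z_i)$. Two points $x,y$ use different indices with probability
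\[
\frac{\sum_z|\mu_x(z)-\mu_y(z)|}{\sum_z\max\{\mu_x(z),\mu_y(z)\}}\le\|\mu_x-\mu_y\|_1 .
\]
Let $S$ be the set of points whose label equals the labels of all their neighbors in $G$. Each point of $Y$ lies in $S$ with probability at least $1/2$. The label is constant on each $r$-connected component of $S$, and every point is within distance $R$ of its label. Hence $S\in\F$.

By Theorem~\ref{thm:main}, the set $Y$ can be colored with $O(\log^8\Delta)$ colors so that every color class lies in $\F$. Neither the number of colors nor $R$ depends on $Y$. A monochromatic component of diameter greater than $2R$ is always witnessed by a finite chain, so compactness gives such a coloring of all of $X$.

Finally, a ball of radius $r$ has at most $(2d+1)^r$ points in $(\Z^d,\ell_1)$, and at most $e^{O_\Gamma(r)}$ points in $\Gamma$.
\end{proof}

\end{document}
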